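\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bK}{\mathbb{K}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\SPSP}[2]{\Sigma^{#1}\Pi\Sigma\Pi^{#2}}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Rank}{Rank}
\DeclareMathOperator{\rk}{rk}
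\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Dir}{Dir}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\title{Polynomial Rank Bounds and PIT for $\Sigma^k\Pi\Sigma\Pi^d$ circuits,\\
and an effective non-linear Edelstein-Kelly theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in characteristic zero, every simple and minimal depth-4 identity with top fan-in $k$ and bottom fan-in $d$ has transcendence degree $O(k^9d^2)$. This settles the characteristic zero case of Conjecture 28 in Beecken, Mittmann and Saxena (Information \& Computation, 2013). It also gives a deterministic polynomial-time black-box identity test for $\SPSP{k}{d}$ circuits for all constants $k$ and $d$. Bounds depending only on $k$ and $d$ were known for $k=3$ (Garg, Oliveira and Sengupta, FOCS 2025) and for $d\le2$ (Garg, Oliveira, Sengupta, Shalmon and Shpilka, CCC 2026).

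By a separate argument, we show that non-linear Edelstein-Kelly configurations of degree $d$ have transcendence degree $O(d^8)$. This holds under a mild non-degeneracy condition, and we show that no bound holds without it.
\end{abstract}

\tableofcontents

\section{Introduction}

The Polynomial Identity Testing (PIT) problem is to decide whether an algebraic circuit computes the zero polynomial. Evaluation at a random point solves it efficiently, and finding a deterministic algorithm is a central problem of algebraic complexity. By depth reduction \cite{AV08}, circuits of depth four already capture much of the general case. This has drawn attention to the class $\SPSP{k}{d}$, which consists of sums of $k$ products of polynomials of degree at most $d$.

For $d=1$, Dvir and Shpilka \cite{DS07} proposed to study the structure of \emph{identities}, that is, of circuits computing zero. In characteristic zero, an identity without redundancy involves a number of independent linear forms that is bounded in terms of $k$ alone \cite{KS09,SS13,BDWY11}. Beecken, Mittmann and Saxena \cite{BMS13} conjectured an analogous bound for every $d$, and showed that it would derandomize PIT for $\SPSP{k}{d}$ circuits. Gupta \cite{Gup14} suggested approaching the problem through non-linear Sylvester-Gallai theorems. That programme has produced rank bounds for $(k,d)=(3,2)$ \cite{PS21}, for $k=3$ \cite{GOS25b}, and for $d=2$ \cite{GOSSS26}.

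In this work we prove a rank bound for all $k$ and $d$, with the conjectured polynomial dependence on both parameters. We also prove a polynomial bound for the Edelstein-Kelly configurations of \cite{GOS25b}. We first define these objects.

\subsection{Depth-4 identities and Edelstein-Kelly configurations}

Throughout the paper, $\bK$ is a field of characteristic zero and $x=(x_1,\dots,x_n)$. A $\SPSP{k}{d}$ circuit is an expression
\[
\Phi=\sum_{j=1}^k T_j,\qquad T_j=\prod_{l=1}^{s}P_{jl},
\]
where the $P_{jl}\in\bK[x]$ are non-zero polynomials of degree at most $d$, not necessarily homogeneous. It is \emph{simple} if $\gcd(T_1,\dots,T_k)=1$, and \emph{minimal} if no non-empty proper subsum of the $T_j$ is zero. We write $\trdeg(\Phi)$ for the transcendence degree of $\{P_{jl}\}$, which is the notion of rank in \cite{BMS13}. We write $\Rank(\Phi)$ for the dimension of their linear span, which is the notion in \cite{GOS25b,GOSSS26}.

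\begin{conjecture}[{\cite[Conjecture 28]{BMS13}, characteristic zero}]\label{conj:bms}
Every simple and minimal $\SPSP{k}{d}$ identity satisfies $\trdeg(\Phi)\le\mathrm{poly}(kd)$.
\end{conjecture}

When $k=3$, a common zero of two gates is a zero of the third. The following definition retains only this property.

\begin{definition}[Edelstein-Kelly configurations \cite{Gup14,GOS25b}]
Let $\cA,\cB,\cC$ be disjoint, non-empty, finite sets of irreducible forms of degree at most $d$, such that no two forms in their union are associate. They are a \emph{$d$-Edelstein-Kelly (EK) configuration} if, for any two forms $f,f'$ from different sets, the product of the forms in the third set lies in the radical of $(f,f')$.

We call the configuration \emph{non-degenerate} if the degree of each form is at most the sum of the degrees of all forms in the other two sets.
\end{definition}

Non-degeneracy is automatic if $d\le2$, or if two of the sets have at least $d$ elements each.

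\subsection{Our Results}

Our main theorem confirms Conjecture~\ref{conj:bms}.

\begin{theorem}[Rank bound for identities]\label{thm:main}
Every simple and minimal $\SPSP{k}{d}$ identity $\Phi$ over a field of characteristic zero satisfies
\[
\trdeg(\Phi)\le 144\,k^9d^2.
\]
\end{theorem}

\begin{corollary}\label{cor:linear}
Every such identity satisfies $\Rank(\Phi)\le\binom{144k^9d^2+d}{d}=(kd)^{O(d)}$.
\end{corollary}

\begin{corollary}\label{cor:pit}
In characteristic zero, $n$-variate $\SPSP{k}{d}$ circuits with at most $s$ factors per gate have a deterministic black-box identity test running in time $(kdsn)^{O(k^{10}d^4)}$. This is polynomial time for all constants $k$ and $d$.
\end{corollary}

Our second theorem concerns configurations, which need not come from identities.

\begin{theorem}[Rank bound for EK configurations]\label{thm:ek}
Let $(\cA,\cB,\cC)$ be a $d$-EK configuration over a field of characteristic zero.
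\begin{enumerate}
\item If it is non-degenerate, then $\trdeg(\cA\cup\cB\cup\cC)\le150\,d^8$, and its linear span has dimension at most $\binom{150d^8+d}{d}$.
\item If it is degenerate, then it extends, in more variables, to $d$-EK configurations of arbitrarily large transcendence degree.
\end{enumerate}
\end{theorem}

\begin{remark}[Lower bounds]\label{rem:lower}
For $k\ge3$, let $T_1,\dots,T_{k-1}$ be products of disjoint sets of $d$ variables, and let $T_k=-\sum_{j<k}T_j$ be a single factor. This identity has transcendence degree $(k-1)d$. For $k=3$ it gives a non-degenerate EK configuration of transcendence degree $2d$. So polynomial growth is necessary in both theorems. We do not determine the optimal exponents.

The linear rank can be exponential in $d$. Let $M=\binom{2d-1}{d}$ and $P=x_1\cdots x_d$, and consider the identity $P^M-z^{dM}-\prod_{\zeta^M=1}(P-\zeta z^d)=0$ over $\bC$. Its first gate is the product of all $M$ monomials of degree $d$ in $x_1,\dots,x_d$.
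\end{remark}

\subsection{Proof overview}

For Theorem~\ref{thm:main}, we look for a large family of lines on which the factors of $\Phi$ have few distinct zeros in total. Such a family forces their Jacobian to have small rank.

\paragraph{Step 1 - The cost of a field:} Let $E$ be a field of algebraic functions of $x$. Its \emph{cost} is the codimension of the cone of directions $v$ such that $E$ is constant on the line $x+tv$. Cost is subadditive. We start from $E=\bK$ and enlarge $E$ at most $k-2$ times. Each time we lower the dimension of the $E$-span of the gates, at polynomial cost.

\paragraph{Step 2 - Low degree relations:} We restrict $\Phi$ to a generic line on which $E$ is constant. If the factors have few zeros there, we stop. Otherwise the module of polynomial relations among some of the gates has a large gap between the degrees of its generators. The relations below the gap define a new field $E'$. This field is killed by every low degree derivation that preserves the zeros of the gates.

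\paragraph{Step 3 - Controlling the cost:} A line through a point of a hypersurface of degree $d$ lies in that hypersurface after $d$ conditions. This is where the bottom fan-in enters. By a dimension count, there are many low degree vector fields along our line which, at each zero of a factor, point along a line contained in that factor. A second gap argument shows that $E'$ is constant in all of these directions, so $E'$ has small cost.

\paragraph{Edelstein-Kelly configurations:} For Theorem~\ref{thm:ek}, we cut the configuration with a generic plane and bound the number of moduli of the resulting curves. The differentials of the coefficients of each curve span a subspace, and triple points give linear relations among these subspaces. A trace inequality then shows that a few curves determine all the others.

\subsection{Summary of contributions \& comparison with previous works}

\paragraph{Comparison with \cite{GOS25b}.} That paper treats $k=3$. Its bound is defined by a recursion through the Ananyan-Hochster functions \cite{AH20}, and no growth rate is given. Theorem~\ref{thm:main} and Corollary~\ref{cor:linear} extend its rank bound to every $k$, and Theorem~\ref{thm:ek} makes its bound on configurations explicit.

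The Edelstein-Kelly theorem in the arXiv version of \cite{GOS25b} is stated without a non-degeneracy hypothesis. Some such hypothesis is needed, as the configuration
\[
\cA=\{x_1^3+x_2^3+x_1x_2x_i : 3\le i\le n\},\qquad \cB=\{x_1\},\qquad\cC=\{x_2\}
\]
shows: any two forms from different sets generate an ideal with radical $(x_1,x_2)$. The rank bound for identities stated in \cite{GOS25b} holds with no extra hypothesis, by Corollary~\ref{cor:linear}.

\paragraph{Comparison with \cite{GOSSS26}.} That paper bounds the linear rank of $\SPSP{k}{2}$ identities by a function of $k$. Corollary~\ref{cor:linear} covers every $d$, with a bound that is polynomial in $k$ for each fixed $d$. To our knowledge, no bound depending only on $k$ and $d$, and no polynomial-time test, was known when $k\ge4$ and $d\ge3$. For $d=1$, the known bounds \cite{SS13,DSW14} are better than ours.

\subsection{Related work}

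\paragraph{Sylvester-Gallai configurations and PIT.} The linear Edelstein-Kelly theorem is from \cite{EK66}. Non-linear Sylvester-Gallai theorems began with Shpilka \cite{Shp20}, and were extended to all degrees in \cite{OS24,GOS25a}. Dutta, Dwivedi and Saxena \cite{DDS21} gave a quasipolynomial-time test for constant $k$ and $d$. For $k=3$, Guo and Wang \cite{GW25} gave a polynomial-time test in every characteristic when one gate is squarefree, and \cite{Guo26} removed that assumption with the Mason-Stothers theorem. Such $abc$ theorems also give tests for sums of high powers \cite{KST26}.

\paragraph{Origin of the techniques.} Pereira and Yuzvinsky \cite{PY08} studied pencils with several completely reducible members, which covers the case $(k,d)=(3,1)$, by degree counts on a foliation. Differentiating a vanishing sum to obtain new relations is the method of \cite{BM86}. The principle that a gap in degrees forces invariance is that of the Grauert-M\"ulich theorem \cite{GM75}. Our count of low degree vector fields is the one in the Tsen-Lang theorem \cite{Lang52}. Lemma~\ref{lem:osculate} is in the spirit of Landsberg's work on osculating lines \cite{Lan03}.

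In Section~\ref{sec:ek}, scaling followed by a trace estimate is the method of \cite{BDWY11,DSW14,DGOS18}. Generic plane sections and normalization appear in \cite{GW25}, and a different potential function is used in \cite{GOS25b}.

\section{Preliminaries}

\subsection{Algebraic preliminaries}

We use the following facts about an extension $F\subseteq L$ of fields of characteristic zero (see \cite[Chapter 16]{Eis95}). The space $\Der_F(L)$ of derivations of $L$ vanishing on $F$ is dual to the space $\Omega_{L/F}$ of differentials. The differentials of a subset of $L$ span a space whose dimension is its transcendence degree over $F$. In particular, an element is algebraic over $F$ exactly when all of $\Der_F(L)$ kills it, and the transcendence degree of a set of polynomials is the rank of its Jacobian. Derivations extend uniquely to fraction fields and to algebraic extensions.

Derivations act on vectors entrywise, and derivations of $L$ act on polynomials over $L$ coefficientwise. A derivation $D$ of $L[t]$ has \emph{degree at most $e$} if $\deg DP\le\deg P+e$ for all $P\in L[t]$.

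The next lemma is an application of the faithful homomorphisms of \cite{BMS13}.

\begin{lemma}\label{lem:span}
A finite set of polynomials of degree at most $d$ and transcendence degree $r$ spans a space of dimension at most $\binom{r+d}{d}$.
\end{lemma}

\begin{proof}
Choose a non-zero $r\times r$ minor of the Jacobian. Substitute constants for the $n-r$ variables that do not index it, keeping the minor non-zero. The algebra generated by the polynomials is a domain of dimension $r$, and so is its image. Hence the substitution is injective on this algebra. It embeds the span in the space of $r$-variate polynomials of degree at most $d$.
\end{proof}

Fix $\epsilon\in\{0,1\}^n$, and define the \emph{$\epsilon$-degree} of $w\in L[t]^n$ to be $\max_a(\deg w_a+\epsilon_a)$. We take $\epsilon=0$ unless stated otherwise. For an $L[t]$-submodule $\cM\subseteq L[t]^n$, let $\cM_\beta$ be the $L$-space of its elements of $\epsilon$-degree at most $\beta$. Let $\rk\cM_\beta$ be the dimension of the $L(t)$-span of $\cM_\beta$. The following is a standard property of minimal bases \cite{For75}.

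\begin{lemma}\label{lem:hilbert}
For every $B\ge0$ we have $\dim_L\cM_B=\sum_{\beta=0}^B\rk\cM_\beta$.
\end{lemma}

\begin{proof}
Map $w\in\cM_\beta$ to the vector whose $a$-th entry is the coefficient of $t^{\beta-\epsilon_a}$ in $w_a$. The kernel is $\cM_{\beta-1}$, and $\cM_{-1}=0$. Call the image $\Lambda_\beta\subseteq L^n$. Multiplication by $t$ shows that $\Lambda_\beta\subseteq\Lambda_{\beta+1}$. Choose a basis adapted to this chain, and lift each basis vector to $\cM$ in the first degree where it appears. The lifts are independent over $L(t)$, because their leading vectors are independent. By induction on $\beta$, each element of $\cM_\beta$ is an $L[t]$-combination of the lifts of $\epsilon$-degree at most $\beta$. Thus $\rk\cM_\beta=\dim\Lambda_\beta=\dim_L\cM_\beta-\dim_L\cM_{\beta-1}$.
\end{proof}

\subsection{Scaling of subspaces}

The following lemma is used only in Section~\ref{sec:ek}. It is a variant of the scaling theorems in \cite{Bar98,For02,BCCT08}, and we include a proof.

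\begin{lemma}\label{lem:scaling}
Let $V_1,\dots,V_m\subseteq\bC^r$ be subspaces, and let $w_1,\dots,w_m,\rho>0$. Suppose that $\sum_i w_i\dim(V_i\cap U)\le\rho\dim U$ for every subspace $U$. Then for every $\rho'>\rho$ there is a Hermitian inner product for which the orthogonal projections $P_i$ onto $V_i$ satisfy $\sum_iw_iP_i\preceq\rho'I$.
\end{lemma}

\begin{proof}
For a Hermitian form $0\prec H\preceq I$, put
\[
\phi(H)=\sum_iw_i\log\det(H|_{V_i})-\rho'\log\det H,
\]
with determinants taken in orthonormal bases for the standard inner product. Let $e=(e_1,\dots,e_r)$ be an orthonormal eigenbasis of $H$, with eigenvalues $\exp(-\lambda_a)$, where $\lambda_1\ge\dots\ge\lambda_r\ge\lambda_{r+1}:=0$. By Cauchy-Binet,
\[
\det(H|_{V_i})=\sum_{A}|\pi_{i,A}(e)|^2\exp\Big(-\sum_{a\in A}\lambda_a\Big),
\]
where the $\pi_{i,A}(e)$ are the normalized Pl\"ucker coordinates of $V_i$ in the basis $e$.

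Fix an orthonormal basis $e^0$. Let $U_a$ be the span of its first $a$ vectors, and let $A_i$ be the set of $a$ with $V_i\cap U_a\ne V_i\cap U_{a-1}$. An echelon basis of $V_i$ shows that $\pi_{i,A_i}(e^0)\neq0$. So there is a constant $C$ such that, for all $e$ near $e^0$,
\[
\phi(H)\ge\sum_a(\lambda_a-\lambda_{a+1})\Big(\rho'a-\sum_iw_i\dim(V_i\cap U_a)\Big)-C\ge(\rho'-\rho)\lambda_1-C.
\]
The unitary group is compact, so the last bound holds for all $e$ with a single constant. Hence $\phi$ attains its minimum at some $H$, which we take as the inner product. If $X\succeq0$ for this inner product, then the form $H((I-\theta X)\,\cdot\,,\cdot)$ is admissible for small $\theta\geq0$. Differentiating $\phi$ at $\theta=0$ gives $\tr\big(X(\rho'I-\sum_iw_iP_i)\big)\ge0$, which proves the lemma.
\end{proof}

\section{Constant Directions and Test Lines}\label{sec:lines}

In this section $\bK$ is algebraically closed, and $K$ is an algebraic closure of $\bK(x)$. All fields contain $\bK$, and all derivations vanish on $\bK$.

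\subsection{The cost of a field}

The partial derivatives extend to commuting derivations of $K$. For $\phi\in K$, let $\nabla^r\phi$ be the symmetric $r$-linear form whose coefficients are the partial derivatives of $\phi$ of order $r$. For a field $M\supseteq K$ and $v\in M^n$, the Taylor expansion
\[
\tau_v:K\to M[[t]],\qquad\tau_v(\phi)=\sum_{r\ge0}\nabla^r\phi(v,\dots,v)\,\frac{t^r}{r!}
\]
is a $\bK$-algebra homomorphism, and $\tau_v(x)=x+tv$.

\begin{definition}[Cost]
For a subfield $E\subseteq K$, let $\Dir(E)\subseteq\mathbb A^n_K$ be the cone defined by the equations $\nabla^r\phi(v,\dots,v)=0$ for all $\phi\in E$ and $r\ge1$. Its points are the vectors $v$ for which $\tau_v$ fixes every element of $E$. We define $\cost(E)=n-\dim\Dir(E)$.
\end{definition}

\begin{lemma}\label{lem:subadd}
We have $\cost(\bK)=0$ and $\cost(EE')\le\cost(E)+\cost(E')$.
\end{lemma}

\begin{proof}
The first claim is clear. The elements fixed by $\tau_v$ form a field, so $\Dir(EE')=\Dir(E)\cap\Dir(E')$. Every component of a cone contains the origin, so the affine dimension theorem applies to components of largest dimension.
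\end{proof}

The next lemma deduces constancy along a whole line from first order information.

\begin{lemma}\label{lem:osculate}
Let $E\subseteq K\subseteq M$ be fields, and let $v\in M^n$. Let $\cD$ be a set of derivations of $M$ that vanish on $E$, and let $\cV\subseteq M^n$ be the span of $\{Dx:D\in\cD\}$. Suppose that $v\in\cV$, and that $Dv\in\cV$ for all $D\in\cD$. Then $v$ is a point of $\Dir(E)$.
\end{lemma}

\begin{proof}
Let $\phi\in E$. We show by induction on $r\geq1$ that $\nabla^r\phi(w,v,\dots,v)=0$ for all $w\in\cV$. The chain rule $D\psi=\nabla\psi(Dx)$ holds for all $\psi\in K$, since it holds on $\bK(x)$. So $\nabla\phi(Dx)=D\phi=0$, which is the case $r=1$.

Assume the claim for $r$. Taking $w=v$ gives $\nabla^r\phi(v,\dots,v)=0$. Applying $D\in\cD$, we get
\[
\nabla^{r+1}\phi(Dx,v,\dots,v)+r\,\nabla^r\phi(Dv,v,\dots,v)=0.
\]
The second term vanishes because $Dv\in\cV$. The vectors $Dx$ span $\cV$, so the claim holds for $r+1$. The lemma follows by taking $w=v$.
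\end{proof}

\begin{lemma}\label{lem:sweep}
Let $L$ be algebraically closed, and identify the vectors of degree at most $\mu$ in $L[t]^n$ with $L^{n(\mu+1)}$. Let $Z$ be the zero set of at most $e$ forms of positive degree on this space. Regard $Z$ as a set of points of $\mathbb A^n_{L(t)}$, and let $Y$ be its Zariski closure there. Then $\dim Y\ge n-e/(\mu+1)$.
\end{lemma}

\begin{proof}
Choose equations for $Y$ with coefficients in $L[t]$. For all but finitely many $\theta\in L$, setting $t=\theta$ in these equations defines a set $Y_\theta\subseteq L^n$ of dimension $\dim Y$. It contains $v(\theta)$ for every $v\in Z$. Evaluation at $\mu+1$ such values is a linear isomorphism taking $Z$ into $Y_{\theta_0}\times\dots\times Y_{\theta_\mu}$. Hence $(\mu+1)\dim Y\ge\dim Z\ge n(\mu+1)-e$.
\end{proof}

\subsection{Test lines}\label{sec:test}

Fix finitely many pairwise non-associate irreducible polynomials $f_i\in\bK[x]$ of degree at most $d$, and a field $E\subseteq K$ of cost $c$.

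Let $u$ be the generic point of a component of $\Dir(E)$ of dimension $n-c$, and let $L$ be an algebraic closure of $K(u)$. Then $L$ is algebraic over $\bK(x,u)$ and has transcendence degree $2n-c$ over $\bK$. The \emph{test line} is
\[
y=x+tu\in L[t]^n.
\]
Let $M$ be the algebraic closure of $L(t)$ inside $L((t))$, and put $K'=\tau_u(K)\subseteq M$. The field $K'$ is an algebraic closure of $\bK(y)$. The isomorphism $\tau_u:K\to K'$ sends $x$ to $y$ and fixes $E$. We use it to transfer the notions above to subfields of $K'$, with $y$ in place of $x$.

\begin{lemma}\label{lem:frame}
There are $\delta_1,\dots,\delta_n\in\Der_\bK(L)$ such that the matrix $J$ with columns $\delta_1y,\dots,\delta_ny$ has non-zero determinant, its first $c$ columns have degree at most $1$, and its other columns are constant in $t$.
\end{lemma}

\begin{proof}
The space $\Der_\bK(L)$ has dimension $2n-c$, so the subspace where $\delta u=0$ has dimension at least $n-c$. The map $\delta\mapsto\delta x\in L^n$ is injective on this subspace, and surjective on $\Der_\bK(L)$. So we can choose the $\delta_a$ such that the vectors $\delta_ax$ form a basis of $L^n$ and $\delta_au=0$ for $a>c$. As $\delta_ay=\delta_ax+t\,\delta_au$, the matrix $J(0)$ is invertible and the degrees are as claimed.
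\end{proof}

In particular, $\det J$ and the entries of the adjugate $\adj J$ have degree at most $c$. For $\omega\in L(t)^n$, define the derivation
\[
D_\omega=\sum_a\omega_a\delta_a,\qquad\text{so that}\qquad D_\omega y=J\omega,\quad D_\omega t=0.
\]
If $\omega\in L[t]^n$, then $D_\omega$ is a derivation of $L[t]$ of degree at most $\deg\omega$.

\begin{definition}[Roots]
A \emph{root} is a zero $\xi\in L$ of some polynomial $f_i(y)\in L[t]$. It is \emph{focal} if $\det J(\xi)=0$, and \emph{ordinary} otherwise. We write $N$ for the number of ordinary roots.
\end{definition}

There are at most $c$ focal roots. Also $0$ is not a root, since $f_i(x)\ne0$.

\begin{lemma}\label{lem:ordinary}
An ordinary root $\xi$ is a zero of $f_i(y)$ for exactly one $i$, and it is a simple zero. We denote this $f_i$ by $f_\xi$.
\end{lemma}

\begin{proof}
Let $p=x+\xi u$. The matrix with columns $\delta_ap$ is $J(\xi)+u\,(\delta_1\xi,\dots,\delta_n\xi)$, which has rank at least $n-1$. So $\bK(p)$ has transcendence degree at least $n-1$. Hence $p$ lies on no variety of codimension at least two defined over $\bK$. Therefore only one $f_i$ vanishes at $p$, and $\nabla f_i(p)\ne0$. Applying the $\delta_a$ to $f_i(p)=0$ gives
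\[
\nabla f_i(p)^{T}J(\xi)=-(\nabla f_i(p)\cdot u)\,(\delta_1\xi,\dots,\delta_n\xi).
\]
The left side is non-zero. Thus $\nabla f_i(p)\cdot u$, the derivative of $f_i(y)$ at $t=\xi$, is non-zero.
\end{proof}

\begin{lemma}\label{lem:few}
We have $\trdeg\{f_i\}\le N+2c$.
\end{lemma}

\begin{proof}
Consider the $K$-linear map $K^n\to L$ given by $\eta\mapsto\eta\cdot u$. Its kernel consists of linear forms vanishing on a variety of dimension $n-c$, so it has dimension at most $c$. The logarithmic derivative of $f_i(y)$ at $t=0$ gives
\[
\nabla f_i(x)\cdot u=-f_i(x)\sum_{\xi}\frac{\ord_\xi f_i(y)}{\xi}.
\]
So all the gradients $\nabla f_i(x)$ are mapped into the $K$-span of the at most $N+c$ elements $1/\xi$. The Jacobian therefore has rank at most $N+2c$.
\end{proof}

\section{Rank bounds and PIT for depth four identities}

Let $\Phi=\sum_{j=1}^kT_j$ be a simple and minimal identity, so that $k\ge2$. Extending the base field affects neither the hypotheses nor the transcendence degree, so we assume that $\bK$ is algebraically closed. Let the $f_i$ be the distinct irreducible factors of the gates. Then $\trdeg(\Phi)\le\trdeg\{f_i\}$.

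For a field $E\subseteq K$, let $\varrho(E)$ be the dimension of the $E$-span of $T_1,\dots,T_k$ in $K$. In the next two subsections we fix $E$ and use the notation of Section~\ref{sec:test}. Our goal is to lower $\varrho(E)$ at small cost when $N$ is large.

\subsection{Low degree relations}

\begin{lemma}\label{lem:gap}
Suppose $N>0$. Then there are integers $1\le m\le k-2$ and $\gamma\ge N/(mk^2)$, a set $I\subseteq[k]$, polynomials $G_j=\lambda_jT_j(y)$ with $\lambda_j\in E\setminus\{0\}$ for $j\in I$, and a field $E'\subseteq L(t)$, such that the following hold.
\begin{enumerate}
\item The $EE'$-span of $T_1(y),\dots,T_k(y)$ has dimension at most $\varrho(E)-m$.
\item Let $D$ be a derivation of $L[t]$ over $\bK$, of degree at most $\gamma-1$, such that $G_j$ divides $DG_j$ for all $j\in I$. Then $D$ vanishes on $E'$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Choosing the gates.} Let $\xi$ be an ordinary root. By Lemma~\ref{lem:ordinary}, $\ord_\xi T_j(y)$ is the multiplicity of $f_\xi$ in $T_j$. By simplicity, these $k$ numbers are not all equal, so they differ on at least $k-1$ of the $\binom k2$ pairs of indices. Hence some pair $\{j_1,j_2\}$ has different orders at $2N/k$ or more ordinary roots. In lowest terms, the numerator or the denominator of $T_{j_1}(y)/T_{j_2}(y)$ then has degree at least $N/k$.

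The matroid of the vectors $T_1,\dots,T_k$ over $E$ is connected. Indeed, suppose the spans of two complementary non-empty subsets met only in $0$. Since $\sum_jT_j=0$, the sum over either subset would vanish, contradicting minimality. In a connected matroid, any two elements lie in a common minimal dependent set \cite[Chapter 4]{Oxl11}. Let $I\ni j_1,j_2$ be such a set, with $|I|=q+1$, and let $\sum_{j\in I}\lambda_jT_j=0$ be its relation. As $\tau_u$ fixes $E$, we have $\sum_{j\in I}G_j=0$.

\emph{Finding a gap.} Let $\bar G_j$ be $G_j$ divided by the gcd of $\{G_j:j\in I\}$, and let $h=\max_j\deg\bar G_j$. Then $h\ge N/k$. Consider the rank $q$ module
\[
\cR=\Big\{\alpha\in L[t]^I:\sum_j\alpha_jG_j=0\Big\}.
\]
For large $B$, the map $\alpha\mapsto\sum_j\alpha_j\bar G_j$ takes the vectors of degree at most $B$ onto the polynomials of degree at most $B+h$. To see this, divide by a $\bar G_j$ of degree $h$, and express the remainder using coprimality. So $\dim_L\cR_B=q(B+1)-h$, and Lemma~\ref{lem:hilbert} gives
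\[
\sum_{\beta\ge0}(q-\rk\cR_\beta)=h.
\]
The terms of this sum are non-increasing. They are at most $q-1\le k-2$, because $(1,\dots,1)\in\cR_0$. Hence some value $m\in\{1,\dots,k-2\}$ is taken $\gamma\ge h/(mk)\ge N/(mk^2)$ times, say for $\beta_0\le\beta\le\beta_0+\gamma-1$.

\emph{The field $E'$.} Let $W\subseteq L(t)^I$ be the span of the vectors $(\alpha_jG_j)_{j}$ with $\alpha\in\cR_{\beta_0}$. It has dimension $q-m$, and it contains $(\alpha_jG_j)_j$ for all $\alpha\in\cR_{\beta_0+\gamma-1}$. Let $E'$ be generated over $\bK$ by the entries of the reduced row echelon basis of $W$.

Since $(G_j)_j\in W$, each $G_j$ is an $E'$-combination of the $q-m$ polynomials $G_{j'}$ in pivot positions. Over $E$, the $G_j$ span a space of dimension $q$, and $\varrho(E)-q$ further gates suffice to span all the $T_j(y)$. This proves item 1.

Let $D$ be as in item 2, and let $\alpha\in\cR_{\beta_0}$. Then $D(\alpha_jG_j)=\alpha'_jG_j$ for polynomials $\alpha'_j$ of degree at most $\beta_0+\gamma-1$, and $\sum_j\alpha'_jG_j=0$. Hence $DW\subseteq W$. Applying $D$ to a row of the echelon basis gives a vector of $W$ that is zero in every pivot position. This vector is zero, so $D$ vanishes on $E'$.
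\end{proof}

The field $E'$ was defined using the test line. We now show that its elements are algebraic functions of the point $y$ alone, so that its cost is defined.

\begin{lemma}\label{lem:descent}
In the situation of Lemma~\ref{lem:gap}, if $\gamma\ge c+2$ then $E'\subseteq K'$.
\end{lemma}

\begin{proof}
For $\delta\in\Der_\bK(L(t))$, put $\delta'=(\det J)\,\delta-D_{(\adj J)\delta y}$. Then $\delta'y=0$. So $\delta'$ kills $K'$, and in particular it kills each $G_j$.

Suppose that $\delta=\partial/\partial t$ or $\delta\in\Der_\bK(L)$. Then $\delta'$ is a derivation of $L[t]$ of degree at most $c+1$, so it kills $E'$ by Lemma~\ref{lem:gap}. These $\delta$ span $\Der_\bK(L(t))$, and $\delta\mapsto\delta'$ is $L(t)$-linear. Hence $\delta'$ kills $E'$ for every $\delta$.

If $\delta y=0$, then $\delta'=(\det J)\delta$. Thus every derivation of $L(t)$ over $\bK(y)$ kills $E'$. So $E'$ is algebraic over $\bK(y)$, and lies in $K'$.
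\end{proof}

\subsection{Controlling the cost}

The bound in the next lemma does not involve $c$. This is what keeps the total cost polynomial in $k$.

\begin{lemma}\label{lem:cost}
In the situation of Lemma~\ref{lem:gap}, if $\gamma\ge8c+2$ then $E'\subseteq K'$ and $\cost(E')\le18(dN/\gamma)^2$.
\end{lemma}

\begin{proof}
The inclusion follows from Lemma~\ref{lem:descent}. Set
\[
b=\lfloor\gamma/2\rfloor,\qquad\mu=\Big\lfloor\frac{b^2}{2dN}\Big\rfloor.
\]
Then $b>4c$ and $b\ge\gamma/3$. Let $z$ be a new variable, killed by all derivations. Let $Z$ be the set of $v\in L[t]^n$ of degree at most $\mu$ such that
\begin{equation}\label{eq:lines}
f_\xi\big(y(\xi)+z\,v(\xi)\big)=0\ \text{ in } L[z],\quad\text{for every ordinary root }\xi.
\end{equation}
The constant terms in $z$ vanish automatically. So $Z$ is defined by at most $dN$ forms of positive degree in the coefficients of $v$.

We will show that every $v\in Z$ is a point of $\Dir(E')$. The Zariski closure of a set of rational points commutes with field extension, so Lemma~\ref{lem:sweep} then gives
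\[
\cost(E')\le\frac{dN}{\mu+1}\le2\Big(\frac{dN}{b}\Big)^2\le18\Big(\frac{dN}{\gamma}\Big)^2.
\]
Fix $v\in Z$, and define two submodules of $L[t]^n$:
\begin{align*}
\cS&=\{w:\ \nabla f_\xi(y(\xi)+z\,v(\xi))\cdot w(\xi)=0\text{ in }L[z]\text{ for every ordinary root }\xi\},\\
\cE&=\{\omega:\ J\omega\in\cS,\text{ and }\textstyle\sum_a\omega_a(\xi)\,\delta_a\xi=0\text{ for every focal root }\xi\}.
\end{align*}
Differentiating \eqref{eq:lines} in $z$ shows that $v\in\cS$.

\medskip\noindent\emph{Claim 1. If $\omega\in\cE$, then $D_\omega$ preserves the ideal $(t-\xi)$ for every root $\xi$. In particular, $G_j$ divides $D_\omega G_j$ for all $j\in I$.}

We must check that $D_\omega(t-\xi)=-\sum_a\omega_a\,\delta_a\xi$ vanishes at $t=\xi$. For focal roots this is part of the definition of $\cE$. For an ordinary root, $D_\omega f_\xi(y)=\nabla f_\xi(y)\cdot J\omega$ vanishes at $\xi$, by the definition of $\cS$ with $z=0$. By Lemma~\ref{lem:ordinary}, $f_\xi(y)=(t-\xi)P$ with $P(\xi)\ne0$, so $D_\omega(t-\xi)$ vanishes at $\xi$. Finally, $G_j$ is an element of $L\setminus\{0\}$ times a product of factors $t-\xi$, so the last assertion follows from the Leibniz rule.

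\medskip\noindent\emph{Claim 2. If $\omega\in\cE$, then $D_\omega v\in\cS$.}

Let $\xi$ be an ordinary root. By \eqref{eq:lines}, $t-\xi$ divides $f_\xi(y+zv)$ in $L[t,z]$. By Claim 1 it also divides
\[
D_\omega f_\xi(y+zv)=\nabla f_\xi(y+zv)\cdot J\omega+z\,\nabla f_\xi(y+zv)\cdot D_\omega v.
\]
The first summand vanishes at $t=\xi$, because $J\omega\in\cS$. So the second does too.

\medskip
We filter $\cS$ by the usual degree. We filter $\cE$ by the $\epsilon$-degree, where $\epsilon_a=1$ for $a\le c$ and $\epsilon_a=0$ for $a>c$. By Lemma~\ref{lem:frame} and Claim 2,
\begin{equation}\label{eq:shift}
\omega\in\cE_\beta\quad\Longrightarrow\quad J\omega\in\cS_\beta\ \text{ and }\ D_\omega v\in\cS_{\beta+\mu}.
\end{equation}
In particular, $\rk\cE_\beta\le\rk\cS_\beta\le\rk\cS_{\beta+\mu}$ for all $\beta$.

\medskip\noindent\emph{Claim 3. There is $\beta$ with $b\le\beta<2b$ and $\rk\cE_\beta=\rk\cS_{\beta+\mu}$.}

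The module $\cS$ is defined by at most $dN$ linear conditions over $L$. By Lemma~\ref{lem:hilbert},
\[
b\,(n-\rk\cS_b)\le\sum_{\beta=0}^b(n-\rk\cS_\beta)=n(b+1)-\dim_L\cS_b\le dN.
\]
Telescoping, we obtain
\[
\sum_{\beta=b}^{2b-1}(\rk\cS_{\beta+\mu}-\rk\cS_\beta)=\sum_{i=0}^{\mu-1}(\rk\cS_{2b+i}-\rk\cS_{b+i})\le\frac{\mu dN}{b}\le\frac b2.
\]
Next, let $B=2b-1$. The matrix $J$ maps the vectors of $\epsilon$-degree at most $B$ injectively onto a subspace of codimension $c$ in the vectors of degree at most $B$. The focal roots impose at most $c$ further conditions on $\cE$. So, by Lemma~\ref{lem:hilbert} again,
\[
\sum_{\beta=0}^{B}(\rk\cS_\beta-\rk\cE_\beta)=\dim_L\cS_B-\dim_L\cE_B\le2c.
\]
Thus the $b$ non-negative integers $\rk\cS_{\beta+\mu}-\rk\cE_\beta$, for $b\le\beta<2b$, have sum at most $b/2+2c<b$. One of them is zero, which proves the claim.

\medskip
Take $\beta$ from Claim 3, and let $\cD=\{D_\omega:\omega\in\cE_\beta\}$. These derivations have degree at most $\beta\le\gamma-1$. By Claim 1 and Lemma~\ref{lem:gap}, they vanish on $E'$. By \eqref{eq:shift} and Claim 3, the vectors $D_\omega y=J\omega$ have the same span as $\cS_{\beta+\mu}$. This span contains $v$, and it contains $Dv$ for all $D\in\cD$. Extend the derivations to $M$, and apply Lemma~\ref{lem:osculate} to $E'\subseteq K'\subseteq M$. It shows that $v$ is a point of $\Dir(E')$.
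\end{proof}

\subsection{Putting it all together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with $E=\bK$, so that $\cost(E)=0$ and $\varrho(E)\le k-1$. Given $E$ of cost $c$, choose a test line, and stop if $N<k^3(8c+2)$.

Otherwise, Lemma~\ref{lem:gap} gives $m$, $\gamma$ and $E'$, with $\gamma\ge N/k^3\ge8c+2$. By Lemma~\ref{lem:cost},
\[
\cost(E')\le18d^2k^4m^2\le18d^2k^5m.
\]
Replace $E$ by the compositum of $E$ and $\tau_u^{-1}(E')$ in $K$, and repeat. This lowers $\varrho(E)$ by at least $m\geq1$. By Lemma~\ref{lem:subadd}, it raises the cost by at most $18d^2k^5m$.

Since $\varrho(E)\ge1$ throughout, the process stops, and at that point $c\le18d^2k^5(k-2)$. By Lemma~\ref{lem:few},
\[
\trdeg(\Phi)\le8k^3c+2k^3+2c\le144d^2k^8(k-2)+2k^3+36d^2k^6\le144k^9d^2.\qedhere
\]
\end{proof}

Corollary~\ref{cor:linear} now follows from Lemma~\ref{lem:span}.

\begin{proof}[Proof of Corollary~\ref{cor:pit}]
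We use the following result of \cite{BMS13} (Theorem 3 of the arXiv version). Suppose the characteristic is zero, and every simple and minimal identity with at most $k$ gates, each a product of $s$ polynomials of degree at most $d$, has transcendence degree less than $R$. Then $n$-variate circuits with these parameters have a deterministic black-box identity test running in time $\mathrm{poly}(dRsn)^{Rkd^2}$. By Theorem~\ref{thm:main}, we may take $R=144k^9d^2+1$.
\end{proof}

\section{Polynomial bounds on Edelstein-Kelly configurations}\label{sec:ek}

We now prove Theorem~\ref{thm:ek}. Until the proof of its second item, $(\cA,\cB,\cC)$ is non-degenerate. Replacing each form by its irreducible factors over $\overline\bK$ preserves the hypotheses and cannot lower the transcendence degree. So we assume that $\bK$ is algebraically closed. We also assume that $n\ge3$ and $|\cA|\ge|\cB|\ge|\cC|$. We denote the forms by $f_i$ and their degrees by $d_i$, and we identify forms with their indices.

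\subsection{Plane sections}

Let $p,u,u'$ be vectors of independent variables. Let $L$ be an algebraic closure of $\bK(p,u,u')$, and let $F_0\subseteq L$ be the algebraic closure of $\bK(u,u')$. Put
\[
g_i=f_i(p+t_1u+t_2u')\in L[t_1,t_2],
\]
and let $X_i\subseteq L^2$ be the curve $g_i=0$. These curves have the following properties.
\begin{itemize}
\item Each $g_i$ is irreducible of degree $d_i$, by Bertini's theorem.
\item The leading form $f_i(t_1u+t_2u')$ of $g_i$ is defined over $F_0$, and $g_i$ has at most $d^2$ other coefficients. In particular, $\deg\delta g_i<d_i$ for $\delta\in\Der_{F_0}(L)$.
\item The leading forms are pairwise coprime, since a generic line misses a variety of codimension two. By B\'ezout's theorem, two curves meet in at most $d^2$ points.
\item A common point of curves from two different sets lies on a curve from the third set.
\end{itemize}

\begin{lemma}\label{lem:fixed}
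Let $i\ne j$ and $\delta\in\Der_{F_0}(L)$. Suppose that $\delta g_j=0$, and that $\delta q=0$ for all $q\in X_i\cap X_j$. Then $g_j$ divides $\delta g_i$.
\end{lemma}

\begin{proof}
The kernel $F'$ of $\delta$ is an algebraically closed field over which $X_j$ is defined. Consider $g_i$ as a function on the smooth projective model of $X_j$. Its zeros and poles lie above $X_i\cap X_j$ or above the points at infinity, so its divisor is defined over $F'$. Riemann-Roch spaces commute with extension of the base field. Hence $g_i=\kappa\phi$ in $L(X_j)$, for some non-zero $\kappa\in L$ and $\phi\in F'(X_j)$.

The derivation $\delta$ acts on $L(X_j)$ and kills $\phi$. So $g_j$ divides $\delta g_i-(\delta\kappa/\kappa)g_i$. If $\delta\kappa\ne0$, then the leading form of $g_j$ would divide that of $g_i$, which is false. Thus $\delta\kappa=0$.
\end{proof}

Let $F$ be an algebraically closed field with $F_0\subseteq F\subseteq L$. Let $V_i\subseteq\Omega_{L/F}$ be the span of the differentials of the coefficients of $g_i$, so that $\dim V_i\le d^2$. We call $X_i$ \emph{known} if $V_i=0$, that is, if $g_i$ is defined over $F$. Two known curves meet only in points of $F^2$. For $q\in L^2$, let $\Omega_q\subseteq\Omega_{L/F}$ be the span of the differentials of its coordinates. We call $q$ \emph{free} if $\dim\Omega_q=2$. A free point lies on no known curve.

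\begin{lemma}\label{lem:meet}
Let $X_i$ be an unknown curve.
\begin{enumerate}
\item If $q\in X_i\setminus F^2$, then $V_i\cap\Omega_q\ne0$.
\item If $X_j$ is also unknown and $V_i\cap V_j=0$, then $X_i\cap X_j$ contains a free point.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $F_i$ be generated over $F$ by the coefficients of $g_i$. Suppose $V_i\cap\Omega_q=0$. Then $q$ has the same transcendence degree over $F_i$ as over $F$. As $q\in X_i\setminus F^2$, this degree is $1$. So $q$ lies on an irreducible curve $\Gamma$ defined over $F$, and $q$ is not algebraic over $F_i$. Hence $\Gamma\cap X_i$ is infinite, and $X_i=\Gamma$. Since the leading form of $g_i$ is defined over $F$, so is $g_i$. This is a contradiction.

(2) By symmetry, assume $d_i\le d_j$. There is $\delta\in\Der_F(L)$ with $\delta g_j=0$ and $\delta g_i\ne0$. As $\deg\delta g_i<d_j$, Lemma~\ref{lem:fixed} gives a point $q\in X_i\cap X_j$ outside $F^2$. If $\dim\Omega_q=1$, then item 1 would give $\Omega_q\subseteq V_i\cap V_j$. So $q$ is free.
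\end{proof}

\subsection{Potential function}

For a set $S$ of curves, let $F_S\subseteq L$ be the algebraic closure of the field generated over $F_0$ by their coefficients. Let $r_i(S)$ be the transcendence degree of $F_{S\cup\{i\}}$ over $F_S$. Give each $i\in\cA$ the weight $w_i=1/|\cA|$, and each $i\in\cB\cup\cC$ the weight $w_i=1/|\cB|$. The total weight is at most $3$. Set $\rho=1/(50d^4)$, and choose $S$ to minimize
\[
\Psi(S)=\rho|S|+\sum_iw_i\,r_i(S).
\]
Since $\Psi(\emptyset)\le3d^2$, we have $|S|\le150d^6$. In this subsection we take $F=F_S$. For a set $S'$ of curves, put $V_{S'}=\sum_{j\in S'}V_j$. Then $r_i(S)-r_i(S\cup S')=\dim(V_i\cap V_{S'})$. By the choice of $S$,
\begin{equation}\label{eq:stable}
\sum_iw_i\dim(V_i\cap V_{S'})\le\rho|S'|\qquad\text{for every }S'.
\end{equation}

\begin{lemma}\label{lem:half}
At least half of the curves in $\cA$, or at least half of the curves in $\cB$, are known.
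\end{lemma}

\begin{proof}
Suppose not. Give a pair $(i,j)\in\cA\times\cB$ the weight $w_iw_j$. The pairs of unknown curves have total weight more than $1/4$. By \eqref{eq:stable} with $S'=\{i\}$, the pairs with $V_i\cap V_j\ne0$ have total weight at most $\rho\le1/8$. Let $\mathcal Q$ be the set of free points lying on a curve of $\cA$ and on a curve of $\cB$. For $q\in\mathcal Q$, let $\alpha_q$ and $\beta_q$ be the total weights of the curves through $q$ in $\cA$ and in $\cB$, respectively. By Lemma~\ref{lem:meet}(2),
\begin{equation}\label{eq:many}
\sum_{q\in\mathcal Q}\alpha_q\beta_q\ge\frac18.
\end{equation}

Fix a basis of $\Omega_{L/F}$. The finitely many subspaces $V_i$ and $\Omega_q$, for $q\in\mathcal Q$, are defined over a finitely generated extension of $\mathbb Q$. We embed it in $\bC$ and regard them as complex subspaces. This preserves the dimensions of their sums and intersections.

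Let $U$ be any complex subspace. The space $\sum_i(V_i\cap U)$ has a basis of vectors taken from the $V_i$. So it lies in some $V_{S'}$ with $|S'|\le\dim U$. By \eqref{eq:stable}, the hypothesis of Lemma~\ref{lem:scaling} holds. Apply that lemma with $\rho'=1/(49d^4)$, and put $P=\sum_iw_iP_i$. Then
\begin{equation}\label{eq:upper}
\tr(P^2)\le\rho'\tr P\le\frac{3}{49d^2}<\frac1{16d^2}.
\end{equation}

Fix $q\in\mathcal Q$. By Lemma~\ref{lem:meet}(1), for each curve $X_i$ through $q$ there is a unit vector $e_{iq}\in V_i\cap\Omega_q$. Let $\sigma_q$ be the total weight of these curves, and let $w=1/|\cB|$ be the largest weight. The positive semidefinite operator $\sum_iw_ie_{iq}e_{iq}^*$ has rank at most $2$ and trace $\sigma_q$. So its square has trace at least $\sigma_q^2/2$. The terms with $i=j$ contribute at most $w\sigma_q$ to this trace. Hence
\[
\sum_{i\ne j:\ q\in X_i\cap X_j}w_iw_j|\langle e_{iq},e_{jq}\rangle|^2\ \ge\ \frac{\sigma_q(\sigma_q-2w)}2\ \ge\ \frac{\alpha_q\beta_q}2.
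\]
The last step uses $\sigma_q\ge\beta_q$ and $\sigma_q\ge\alpha_q+2w$. The latter holds because curves of both $\cB$ and $\cC$ pass through $q$.

Finally, $\tr(P_iP_j)$ is non-negative, and it is at least $|\langle e_{iq},e_{jq}\rangle|^2$ for each of the at most $d^2$ points $q\in\mathcal Q\cap X_i\cap X_j$. Summing over $q$ and using \eqref{eq:many}, we get $\tr(P^2)\ge1/(16d^2)$. This contradicts \eqref{eq:upper}.
\end{proof}

\begin{lemma}\label{lem:spread}
Suppose $|\cB|\ge4d$. Let $(\mathcal X,\mathcal Y,\mathcal Z)$ be an ordering of the three sets with $\mathcal Z\ne\cA$. If $\mathcal Y$ has at least $|\cB|/2$ known curves, then every curve in $\mathcal X$ is known.
\end{lemma}

\begin{proof}
Suppose $i\in\mathcal X$ is unknown, and choose $\delta\in\Der_F(L)$ with $\delta g_i\ne0$. Fewer than $d$ of the $g_j$ divide $\delta g_i$. By Lemma~\ref{lem:fixed}, at least $|\cB|/2-d\ge|\cB|/4$ known curves $j\in\mathcal Y$ meet $X_i$ in a point $q_j\notin F^2$. Such a point has $\dim\Omega_{q_j}=1$, and it lies on no other known curve. So the points $q_j$ are distinct, and each lies on an unknown curve $l\in\mathcal Z$. By Lemma~\ref{lem:meet}(1), $\Omega_{q_j}\subseteq V_i\cap V_l$.

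Each curve of $\mathcal Z$ contains at most $d^2$ of these points. Hence at least $|\cB|/(4d^2)$ curves $l\in\mathcal Z$ have $V_l\cap V_i\ne0$. Their total weight is at least $1/(4d^2)>\rho$. This contradicts \eqref{eq:stable} with $S'=\{i\}$.
\end{proof}

\subsection{Putting it all together}

\begin{proof}[Proof of Theorem~\ref{thm:ek}]
(1) It suffices to find a set $S$ of at most $150d^6$ curves such that every curve is known over $F_S$. Indeed, then $f_i(p)=g_i(0,0)\in F_S$ for all $i$. The coordinates of $p$ are algebraically independent over $F_0$, so
\[
\trdeg\{f_i\}=\trdeg_{F_0}\{f_i(p)\}\le d^2|S|\le150d^8.
\]
The bound on the linear span then follows from Lemma~\ref{lem:span}.

\emph{Case $|\cB|\ge4d$.} Let $S$ minimize $\Psi$, and apply Lemma~\ref{lem:half}. If half of $\cA$ is known, then Lemma~\ref{lem:spread} with the ordering $(\cB,\cA,\cC)$ shows that all of $\cB$ is known. So in either case half of $\cB$ is known. Now apply Lemma~\ref{lem:spread} with the orderings $(\cA,\cB,\cC)$, $(\cB,\cA,\cC)$ and $(\cC,\cA,\cB)$ in turn. This shows that every curve is known.

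\emph{Case $|\cB|<4d$.} Take $S=\cB\cup\cC$ and $F=F_S$. Let $i\in\cA$ and $\delta\in\Der_F(L)$. For $j\in S$, each point of $X_i\cap X_j$ lies on two known curves, and so belongs to $F^2$. By Lemma~\ref{lem:fixed}, $\prod_{j\in S}g_j$ divides $\delta g_i$. Non-degeneracy gives $\deg\delta g_i<d_i\le\sum_{j\in S}d_j$. So $\delta g_i=0$ for every $\delta$, and $X_i$ is known.

(2) We return to an arbitrary field $\bK$ of characteristic zero. Relabel the sets so that some $A\in\cA$ has $e:=\deg A-\deg Q>0$, where $Q$ is the product of the forms in $\cB\cup\cC$. Take new variables $z_1,\dots,z_r$, and add the forms $A+Qz_l^e$ to $\cA$. They are irreducible, by Eisenstein's criterion at the prime $A$ and Gauss's lemma. They are algebraically independent. Each is congruent to $A$ modulo every form in $\cB\cup\cC$, so the EK conditions still hold. The new configuration has transcendence degree at least $r$.
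\end{proof}

\section{Conclusion}

We have shown that simple and minimal $\SPSP{k}{d}$ identities in characteristic zero have transcendence degree polynomial in $k$ and $d$. This gives polynomial-time black-box PIT for all constant $k$ and $d$. We have also proved a polynomial bound for non-degenerate Edelstein-Kelly configurations.

Two questions remain open. The first is the true order of growth. The examples in Remark~\ref{rem:lower} are consistent with $O(kd)$ for identities and $O(d)$ for configurations, and our arguments do not reach these bounds. The second is positive characteristic. There the rank can grow with $s$, and \cite{BMS13} conjecture a bound polynomial in $k$, $d$ and $\log s$. Our proofs use characteristic zero in an essential way, through the Taylor expansions of Section~\ref{sec:lines} and the Hermitian scaling of Section~\ref{sec:ek}.

\end{document}
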